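\documentclass[11pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{classical}{The Beckner--Escobar Trace Inequality}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}

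\title[Blaschke rolling and sharp trace inequalities]{Blaschke rolling and the sharp Sobolev trace inequality in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sharp Sobolev trace inequalities of the Euclidean unit ball hold on every compact manifold of non-negative sectional curvature whose boundary has principal curvatures at least $1$. The result covers all dimensions and all exponents, including the critical one. It confirms, for sectional curvature, the inequalities conjectured by X.~Wang, which are known to fail for Ricci curvature. The proof cuts the manifold into chords and applies a form of Blaschke's rolling theorem to each of them.
\end{abstract}

\maketitle

\section{Introduction}

The best constant in the Sobolev trace inequality was found by Escobar \cite{E88} and Beckner \cite{Be93}. In the unit ball $B \subset \mathbb R^n$, and together with the subcritical exponents treated by Beckner, the result reads as follows.

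\begin{classical}
Let $n \ge 3$ and $2 < p \le 2(n-1)/(n-2)$. Then every $u \in H^1(B)$ satisfies
\begin{equation}
\label{Eq:BE}
\left(\frac{1}{|\partial B|}\int_{\partial B} |u|^p\right)^{2/p} \le \frac{p-2}{|\partial B|}\int_B |\nabla u|^2 + \frac{1}{|\partial B|}\int_{\partial B} u^2 .
\end{equation}
\end{classical}

The analogous inequalities on the round sphere belong to comparison geometry. By theorems of Ilias \cite{Il} and of Bidaut-V\'eron and V\'eron \cite{BV}, they hold with the same constants on every closed $n$-manifold with $\Ric \ge n-1$. This one statement contains both the eigenvalue estimate of Lichnerowicz and the volume estimate of Bishop.

Wang \cite{Wa} proposed a counterpart for compact manifolds with $\Ric \ge 0$ whose boundary has principal curvatures at least $1$. He conjectured that the Euler--Lagrange equation of \eqref{Eq:BE} has only constant positive solutions on such a manifold, the ball with the critical exponent being the only exception. This would give \eqref{Eq:BE} on the manifold. In turn, \eqref{Eq:BE} would give a sharp upper bound for the area of the boundary, as well as Escobar's conjecture \cite{E99} that the first non-zero Steklov eigenvalue is at least $1$.

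Counterexamples to the conjectures of Escobar and Wang were found in 2026; see Jiang and Sun \cite{JS} and the references there. Since the Steklov estimate is the linearization of \eqref{Eq:BE} at the constants, non-negative Ricci curvature does not suffice for any exponent $p$.

For non-negative \emph{sectional} curvature there are positive results. Xia and Xiong \cite{XX} proved the Steklov estimate in all dimensions. Guo, Hang and Wang \cite{GHW} settled the two-dimensional case, and obtained \eqref{Eq:BE} for $3 \le n \le 8$ in the subcritical range $2 < p \le 9(n-1)/(5n-9)$. Further partial results are due to Cai \cite{Cai}, and the uniqueness problem in the ball itself was solved by Gu and Li \cite{GL}. These works rely on integral identities for the Euler--Lagrange equation. To the best of our knowledge, the critical exponent has not been reached in any dimension $n \ge 3$, even for uniformly convex bodies in $\mathbb R^n$.

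The same class of domains appears in Blaschke's rolling theorem. Drach \cite{Dr} showed, under an assumption on the injectivity radius, that a uniformly convex domain in a manifold with a lower bound on sectional curvature rolls freely inside a ball of the model radius. He deduced sharp bounds for its diameter, volume and boundary area.

In this paper we prove \eqref{Eq:BE} for non-negative sectional curvature in all dimensions and for all exponents, and we determine the equality cases. Sectional curvature enters only through a rolling property of chords: for manifolds with this property, $\Ric \ge 0$ is enough. We also treat negative lower curvature bounds and Alexandrov spaces. The proof of the inequality does not use the Euler--Lagrange equation, and we make no claim about its non-minimizing solutions. Some open questions are collected at the end.

\section{Preliminaries and statement of the main results}

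\subsection{Preliminaries}

Unless we say otherwise, $(D,g)$ is a smooth compact connected Riemannian manifold of dimension $n \ge 2$ with non-empty boundary $\Sigma$. No ambient manifold is needed. We write $\Vol$ for the volume measure on $D$, $A$ for the area measure on $\Sigma$, $|\Sigma| = A(\Sigma)$, $\nu$ for the outward unit normal, and $\rho = \dist(\cdot, \Sigma)$.

\begin{definition}[$\lambda$-convexity]
For a constant $\lambda > 0$, we call $D$ \emph{$\lambda$-convex} if all principal curvatures of $\Sigma$ are at least $\lambda$. The sign is chosen so that the Euclidean unit ball is $1$-convex. We call $D$ \emph{strictly convex} if it is $\lambda$-convex for some $\lambda>0$.
\end{definition}

If $D$ is strictly convex, every shortest path in $D$ is a geodesic and can meet $\Sigma$ only at its ends. A \emph{chord} is a shortest path with both ends on $\Sigma$.

\begin{definition}[Rolling condition]
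Let $D$ be strictly convex, and let $\lambda$ be a smooth positive function on $\Sigma$. We call $D$ \emph{$\lambda$-rolling} if every chord of length $\ell>0$ that leaves a point $x \in \Sigma$ at the angle $\phi$ to the inward normal satisfies
\begin{equation}
\label{Eq:Roll}
\cos \phi \ge \frac{\lambda(x)\,\ell}{2}.
\end{equation}
\end{definition}

In $\mathbb R^n$, condition \eqref{Eq:Roll} says precisely that $D$ lies in the ball of radius $1/\lambda(x)$ tangent to $\Sigma$ at $x$. Thus Blaschke's classical theorem states that $\lambda$-convex bodies are $\lambda$-rolling.

For $c \le 0$, let $\sn_c$ solve $y''+cy=0$ with $y(0)=0$, $y'(0)=1$, and put $\ct_c = \sn_c'/\sn_c$. For $\lambda > \sqrt{-c}$, the radius $R_\lambda$ is defined by $\ct_c(R_\lambda) = \lambda$.

Put $p_* = 2(n-1)/(n-2)$ if $n \ge 3$, and $p_*=\infty$ if $n=2$. A finite exponent $p$ is \emph{admissible} if $1 \le p \le p_*$. Given a finite non-zero measure $\sigma$ on $\Sigma$, let $\|u\|_p$ be the $L^p$-norm with respect to the probability measure $\sigma/\sigma(\Sigma)$, and define
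\[
\F_p(u;\sigma) := \sigma(\Sigma)\,\frac{\|u\|_p^2 - \|u\|_2^2}{p-2} \quad (p \neq 2), \qquad
\F_2(u;\sigma) := \frac12 \int_\Sigma u^2 \log \frac{u^2}{\|u\|_2^2}\, d\sigma .
\]
The second expression is the limit of the first as $p \to 2$. Inequality \eqref{Eq:BE} says that $\F_p(u;A) \le \int_B |\nabla u|^2$.

\subsection{Statements of the main results}

Our main result is the following.

\begin{MainTheorem}[Sharp trace inequality for $\lambda$-convex domains]
\label{Thm:A}
Let $D$ be $\lambda$-convex, of dimension $n \ge 2$, with $\sec(D) \ge 0$.

\textbf{I.} For every admissible $p$ and every $u \in H^1(D)$,
\begin{equation}
\label{Eq:Main}
\lambda\, \F_p(u;A) \le \int_D |\nabla u|^2 \, d\Vol .
\end{equation}

\textbf{II.} If $p>2$ and equality holds for a non-constant $u$, then $n \ge 3$, $p = p_*$, and $D$ is isometric to the Euclidean ball of radius $1/\lambda$.
\end{MainTheorem}

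The extremals in the ball are known \cite{E88, Be93}: the non-constant ones are the multiples of $|x-q|^{2-n}$ with $q$ outside the closed ball. Inserting $u = 1+\eps v$ in \eqref{Eq:Main} and letting $\eps \to 0$ recovers the Steklov estimate of Xia and Xiong. That estimate is an equality in the ball, so the constant in \eqref{Eq:Main} is optimal for every $p$.

The case $p=2$ extends Beckner's theorem on the Poisson semigroup of the sphere \cite{Be92}.

\begin{MainCorollary}[Hypercontractivity]
Let $D$ be as in Theorem~\ref{Thm:A}, and let $\Lambda$ be its Dirichlet-to-Neumann operator. If $1<p\le q<\infty$ and $e^{2\lambda t} \ge (q-1)/(p-1)$, then $\|e^{-t\Lambda} f\|_q \le \|f\|_p$ for all $f \in L^p(\Sigma)$, where the norms are taken with respect to $A/|\Sigma|$.
\end{MainCorollary}

\begin{proof}
For harmonic $u$ and $p=2$, inequality \eqref{Eq:Main} reads
\[
\int_\Sigma u^2 \log\frac{u^2}{\|u\|_2^2}\,dA \le \frac2\lambda \int_\Sigma u\, \Lambda u\, dA.
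\]
Since $e^{-t\Lambda}$ is a symmetric Markov semigroup, the claim follows from Gross's theorem \cite{Gr}.
\end{proof}

The critical case concerns the boundary Yamabe problem. For $n \ge 3$, let $Q(D)$ be the infimum of
\[
\int_D \Big(|\nabla u|^2 + \frac{n-2}{4(n-1)} \scal \cdot\, u^2\Big) d\Vol + \frac{n-2}{2}\int_\Sigma H u^2\, dA
\]
subject to $\int_\Sigma |u|^{p_*} dA = 1$, where $H$ is the average of the principal curvatures.

\begin{MainCorollary}[Comparison for the boundary Yamabe constant]
\label{Cor:Yamabe}
If $D$ is as in Theorem~\ref{Thm:A} and $n \ge 3$, then $Q(D) \ge \frac{n-2}{2}\, \lambda\, |\Sigma|^{1/(n-1)}$.
\end{MainCorollary}

\begin{proof}
Use $\scal \ge 0$, $H \ge \lambda$, and \eqref{Eq:Main} with $p=p_*$.
\end{proof}

Every manifold satisfies $Q(D) \le \frac{n-2}{2} |\mathbb S^{n-1}|^{1/(n-1)}$ \cite{E92}. Hence Corollary~\ref{Cor:Yamabe} contains the area bound $|\Sigma| \le \lambda^{1-n}|\mathbb S^{n-1}|$ of \cite[Corollary~2]{Dr}.

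The next theorem shows that the inequalities conjectured by Escobar and Wang become true for Ricci curvature when $\lambda$-convexity is replaced by rolling. The rolling radius may even vary from point to point.

\begin{MainTheorem}[Sharp trace inequality for Ricci curvature]
\label{Thm:B}
Let $\Ric(D) \ge 0$, and let $D$ be $\lambda$-rolling for a smooth positive function $\lambda$ on $\Sigma$. Then for every admissible $p$ and every $u \in H^1(D)$,
\[
\F_p(u;\lambda A) \le \int_D |\nabla u|^2\, d\Vol.
\]
\end{MainTheorem}

For a negative lower curvature bound, the Dirichlet energy is replaced by the energy of the conformal Laplacian of the model space.

\begin{MainTheorem}[Sharp trace inequality for a negative curvature bound]
\label{Thm:C}
Let $D$ be $\lambda$-convex with $\sec(D) \ge c$, where $c<0$ and $\lambda > \sqrt{-c}$. Put $k = \sqrt{\lambda^2+c}$. Then for every admissible $p$ and every $u \in H^1(D)$,
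\begin{equation}
\label{Eq:Hyp}
k\, \F_p(u;A) \le \int_D \Big(|\nabla u|^2 + \frac{n(n-2)c}{4}\, u^2\Big) d\Vol + \frac{(n-2)(\lambda-k)}{2} \int_\Sigma u^2\, dA .
\end{equation}
The inequality is sharp in the ball of radius $R_\lambda$ in the hyperbolic space of curvature $c$.
\end{MainTheorem}

Finally, smoothness is not needed for \eqref{Eq:Main}. Let $D$ be a compact $n$-dimensional Alexandrov space of curvature $\ge 0$ with non-empty boundary $\Sigma$, and let $\Vol$ and $A$ be the Hausdorff measures of dimensions $n$ and $n-1$. We call $D$ \emph{$\lambda$-convex} if $\rho \le 1/\lambda$ and
\begin{equation}
\label{Eq:w}
w := \frac{\rho}{\lambda} - \frac{\rho^2}{2} \quad \text{satisfies} \quad (w \circ \gamma)'' \le -1
\end{equation}
along all unit-speed shortest paths $\gamma$, in the sense of distributions. This follows from the local notion of $\lambda$-convexity due to Alexander and Bishop \cite[Theorem~1.8]{AB}. It holds for every convex body $\bigcap_i B(x_i,1/\lambda)$ in $\mathbb R^n$, since there $w = \inf_i (\lambda^{-2} - |x-x_i|^2)/2$.

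\begin{MainTheorem}[Sharp trace inequality in Alexandrov spaces]
\label{Thm:D}
Let $D$ be a compact $\lambda$-convex Alexandrov space of curvature $\ge 0$ and dimension $n \ge 2$. Then \eqref{Eq:Main} holds for every admissible $p$ and every Lipschitz function $u$, with $|\nabla u|$ the pointwise Lipschitz constant.
\end{MainTheorem}

In this setting there are new extremals; see Remark~\ref{Rem:Lens}.

The proofs rest on a decomposition of $D$ into weighted chords, which we obtain in Section~\ref{Sec:Chords} from the needle decomposition of Klartag \cite{Kl} and Cavalletti--Mondino \cite{CM}. It reduces the trace inequality to an inequality on a two-point space. The rolling condition is exactly what makes the length of the chord cancel in this reduction. Theorems~\ref{Thm:A} and \ref{Thm:B} are proved in Section~\ref{Sec:AB}, and Theorems~\ref{Thm:C} and \ref{Thm:D} in Sections~\ref{Sec:C} and \ref{Sec:D}.

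\section{The chord decomposition theorem}
\label{Sec:Chords}

We first recall why $\lambda$-convex domains are $\lambda$-rolling. The Hessian estimate below is known: it goes back to Kasue \cite{Ka82} and is also used in \cite{XX, GHW}. Its consequence \eqref{Eq:Roll} is the radial angle comparison of \cite{BD, Dr} with the origin moved to the boundary. We include a proof, which needs no bound on the injectivity radius.

\begin{proposition}
\label{Prop:Roll}
Let $D$ be smooth and $\lambda$-convex with $\sec(D) \ge c$, where $c \le 0$ and $\lambda > \sqrt{-c}$. Put $R = R_\lambda$. Then $\rho \le R$, and the function $h := \int_0^{R-\rho} \sn_c$ satisfies
\begin{equation}
\label{Eq:Hess}
(h \circ \gamma)'' + c\, (h \circ \gamma) \ge 1
\end{equation}
along unit-speed geodesics, in the sense of distributions. If $c=0$, then \eqref{Eq:w} holds and $D$ is $\lambda$-rolling.
\end{proposition}

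\begin{proof}
Let $x$ be an interior point, $r = \rho(x)$, and let $\xi \colon [0,r] \to D$ be a unit-speed shortest path from $\Sigma$ to $x$. The function $j(s) = \sn_c(R-s)$ satisfies $j''+cj=0$ and $j'(0) = -\lambda j(0)$. So for a parallel unit field $E \perp \dot\xi$ and $b \le r$, the index form of $jE$ on $[0,b]$ relative to $\Sigma$ is at most
\begin{equation}
\label{Eq:Index}
\int_0^b (j'^2 - c j^2)\, ds - \lambda j(0)^2 = j(b) j'(b).
\end{equation}
If $r>R$, the choice $b=R$ produces a focal point of $\Sigma$ on $\xi$ before $x$, which is impossible. Hence $\rho \le R$.

Suppose first that $\rho<R$ everywhere. Let $\gamma(0)=x$ and $\dot\gamma(0) = a_1\dot\xi(r) + a_2 E(r)$, where $a_1^2+a_2^2=1$. Take a variation of $\xi$ by curves from $\Sigma$ to $\gamma(t)$ with the variation field $a_1 (s/r) \dot\xi + a_2 (j(s)/j(r))E$. Their lengths satisfy $L(t) \ge \rho(\gamma(t))$, $L(0)=r$ and $L'(0)=a_1$. By \eqref{Eq:Index}, $L''(0) \le -a_2^2 \ct_c(R-r)$. Thus $\int_0^{R-L(t)} \sn_c$ supports $h \circ \gamma$ from below at $t=0$, and its second derivative there is at least $\sn_c'(R-r) = 1 - c\,h(x)$. This proves \eqref{Eq:Hess}. In general, apply this case to $\lambda'<\lambda$ and let $\lambda' \to \lambda$.

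If $c=0$, then $w = R^2/2-h$, which gives \eqref{Eq:w}. On a unit-speed chord of length $\ell$ we get $w(\gamma(s)) \ge s(\ell-s)/2$. Comparing the derivatives at $s=0$ yields $\lambda^{-1}\cos\phi \ge \ell/2$.
\end{proof}

For the rest of this section, $D$ is either a strictly convex manifold with $\Ric \ge 0$, or a compact Alexandrov space of curvature $\ge 0$ with boundary. We use the following form of the localization theorem. For manifolds it is due to Klartag \cite{Kl}, and we apply it to the geodesically convex interior of $D$. For Alexandrov spaces it follows from \cite[Theorem~5.1]{CM}, since they are non-branching and satisfy the condition $\mathrm{CD}(0,n)$ \cite{Pe}.

\begin{theorem}[Needle decomposition \cite{Kl, CM}]
\label{Thm:Needle}
Let $f$ be a bounded Borel function on $D$ with $\int f\, d\Vol = 0$. Then there is a disintegration $\Vol = \int m_I \, d\mathfrak q(I)$ into finite measures such that, for $\mathfrak q$-almost every $I$, we have $\int f\, dm_I = 0$ and one of the following holds: $m_I$ is a point mass, or $m_I = J(s)\,ds$ on a unit-speed shortest path $I$ with $J^{1/(n-1)}$ concave.
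\end{theorem}

We need to localize a condition imposed on $\Sigma$ rather than on $D$. To do so we thicken $\Sigma$ to a collar, whose width is governed by the following definition.

\begin{definition}[Rolling function]
\label{Def:RollF}
A continuous function $w \ge 0$ on $D$ with zero set $\Sigma$ is a \emph{rolling function} if for every $\delta>0$ and all sufficiently small $\eps>0$, every shortest path $I$, of length $\ell$, satisfies one of the following alternatives:
\begin{enumerate}
\item[(a)] $I \cap \{w<\eps\}$ has diameter at most $\delta$;
\item[(b)] $\ell>\delta$, and $I \cap \{w<\eps\}$ consists of two intervals, one at each end of $I$, each of length at most $2(1+\delta)\eps/\ell$.
\end{enumerate}
We associate with $w$ the measures $\sigma_\eps := \eps^{-1} \Vol|_{\{w<\eps\}}$.
\end{definition}

\begin{lemma}
\label{Lem:RollF}
\begin{enumerate}
\item[(i)] If $D$ is smooth and $\lambda$-rolling, then it has a rolling function with $\sigma_\eps \to \lambda A$ weakly as $\eps \to 0$.
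\item[(ii)] If $D$ is a $\lambda$-convex Alexandrov space, then the function $w$ in \eqref{Eq:w} is a rolling function.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Extend $\lambda$ to a smooth positive function on $D$. Let $w$ be smooth, positive in the interior, and equal to $\rho/\lambda$ near $\Sigma$. Then $\sigma_\eps \to \lambda A$.

Fix $\delta$, and suppose that paths $I_i$ of lengths $\ell_i$ violate both (a) and (b) for some $\eps_i \to 0$. A subsequence converges in $C^1$ to a shortest path $I$ of length $\ell \ge \delta$ that contains two distinct points of $\Sigma$. By strict convexity these are the ends of $I$, and $w>0$ between them. By \eqref{Eq:Roll}, the inward derivative of $w$ along $I$ at either end is at least $\ell/2$. Hence, for large $i$, the inward derivative of $w$ along $I_i$ is at least $\ell_i/(2(1+\delta))$ on two end intervals of a fixed length, and $w>\eps_i$ on the rest of $I_i$. Since $w \ge 0$, either (a) or (b) holds for $I_i$, a contradiction.

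(ii) At the midpoint of a segment of length $L$ we have $w \ge L^2/8$. So every component of $I \cap \{w<\eps\}$ has length at most $\sqrt{8\eps}$. Suppose that (a) fails, so that $\ell>\delta$, and that $\eps$ is small in terms of $\delta$. Identify $I$ with $[0,\ell]$. By concavity, $I\cap\{w \ge \eps\} = [a,b]$, where $0<a<b<\ell$ and $b-a \ge \ell - 2\sqrt{8\eps} \ge \ell/(1+\delta)$.

The concave function $w(s) + (s-a)(s-b)/2$ equals $\eps$ at $a$ and $b$, so it is at most $\eps$ at $s=0$. As $w(0) \ge 0$, this gives $a \le 2\eps/b \le 2(1+\delta)\eps/\ell$. The other end is treated in the same way.
\end{proof}

Let $\mathcal G$ be the space of constant-speed shortest paths $\gamma \colon [0,1] \to D$, constant paths included. It is compact in the uniform topology. Write $\ell(\gamma)$ for the length. For $\theta \in [0,1]$ put
\[
J_\theta(t) := \Big((1-t)(1-\theta)^{\frac1{n-1}} + t\,\theta^{\frac1{n-1}}\Big)^{n-1}.
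\]
To each pair $(\gamma,\theta) \in \mathcal G \times [0,1]$ we attach a measure at the ends of $\gamma$ and a measure along $\gamma$:
\[
e_{\gamma,\theta}(f) := (1-\theta) f(\gamma(0)) + \theta f(\gamma(1)), \qquad
\mu_{\gamma,\theta}(f) := \frac{\ell(\gamma)^2}{2} \int_0^1 f(\gamma(t))\, J_\theta(t)\, dt .
\]
For continuous $f$, both expressions are continuous in $(\gamma,\theta)$.

\begin{theorem}[Chord Decomposition Theorem]
\label{Thm:Chord}
Let $w$ be a rolling function on $D$, and let $\sigma \neq 0$ be a weak limit of $\sigma_\eps$ along a sequence $\eps \to 0$. Let $\psi \in C(\Sigma)$ satisfy $\int \psi \, d\sigma = 0$. Then there is a finite measure $\pi$ on $\mathcal G \times [0,1]$, concentrated on paths with both ends on $\Sigma$, such that
\begin{enumerate}
\item[(i)] $\sigma = \int e_{\gamma,\theta}\, d\pi$;
\item[(ii)] $e_{\gamma,\theta}(\psi) = 0$ for $\pi$-almost every $(\gamma,\theta)$;
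\item[(iii)] $\Vol \ge \int \mu_{\gamma,\theta}\, d\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Extend $\psi$ continuously to $D$. Its mean value $\bar\psi_\eps$ with respect to $\sigma_\eps$ tends to $0$ along the sequence. Fix $\delta<1/4$, and take $\eps \le \delta^3/4$ from the sequence, so small that Definition~\ref{Def:RollF} applies.

Apply Theorem~\ref{Thm:Needle} to $(\psi - \bar\psi_\eps)\mathbf 1_{\{w<\eps\}}$. Put $m_I^\eps = \eps^{-1} m_I|_{\{w<\eps\}}$, and let $\omega_I$ be the mass of this measure. Then
\begin{equation}
\label{Eq:Collar}
\sigma_\eps = \int m_I^\eps \, d\mathfrak q(I), \qquad \int \psi\, dm_I^\eps = \omega_I\, \bar\psi_\eps .
\end{equation}
We discard the needles with $\omega_I=0$ and regard the others as closed paths. To each of them we assign a measure $\pi_I$ of mass $\omega_I$ on $\mathcal G \times [0,1]$ such that
\begin{equation}
\label{Eq:Dominate}
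\int \mu_{\gamma,\theta}\, d\pi_I \le (1+2\delta)^n\, m_I .
\end{equation}

If $I$ is a point or satisfies (a), let $\pi_I$ be the image of $m_I^\eps$ under the map $x \mapsto (\text{constant path at } x,\, 0)$. The left side of \eqref{Eq:Dominate} is then zero.

Otherwise $I = [0,\ell]$ satisfies (b). Denote its end intervals by $[0,a)$ and $(b,\ell]$. Their lengths are at most $2(1+\delta)\eps/\delta \le \delta^2$, so $\ell' := b-a \ge \delta/2$. Let $\gamma \in \mathcal G$ parametrize $[a,b]$, and define $\theta$ by $m_I^\eps((b,\ell]) = \theta\, \omega_I$. Let $\pi_I$ give the mass $\omega_I/2$ to $(\gamma,\theta)$ and the same mass to the reversed pair $(\gamma(1-\cdot),1-\theta)$. These two pairs define the same measures $e$ and $\mu$.

Since $J^{1/(n-1)}$ is concave and non-negative, for $0<s<a$ we have
\[
J(s) \le \Big(\frac{b-s}{b-a}\Big)^{n-1} J(a) \le (1+2\delta)^{n-1} J(a).
\]
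Integrating over $[0,a)$ and using $a \le 2(1+\delta)\eps/\ell'$, and then arguing likewise at the other end, we obtain
\[
(1-\theta)\,\omega_I \le (1+2\delta)^n\, \frac{2J(a)}{\ell'}, \qquad \theta\,\omega_I \le (1+2\delta)^n\, \frac{2J(b)}{\ell'} .
\]
Concavity of $J^{1/(n-1)}$ on $[a,b]$ now gives
\[
\frac{\ell'}{2}\, \omega_I\, J_\theta(t) \le (1+2\delta)^n J(a+t\ell'), \qquad t \in [0,1].
\]
As $ds = \ell' dt$, this proves \eqref{Eq:Dominate}.

The measure $\pi_I$ is a Borel function of $m_I$, so we may put $\pi_\eps = \int \pi_I \, d\mathfrak q(I)$. Its mass is $\sigma_\eps(D)$, and it is concentrated on paths with both ends in $\{w \le \eps\}$. Let $o_f$ denote the modulus of continuity of $f \in C(D)$. By \eqref{Eq:Collar} and \eqref{Eq:Dominate},
\begin{gather*}
\Big| \int e_{\gamma,\theta}(f)\, d\pi_\eps - \int f \, d\sigma_\eps \Big| \le o_f(\delta)\, \sigma_\eps(D), \qquad
\int |e_{\gamma,\theta}(\psi)|\, d\pi_\eps \le \big(o_\psi(\delta) + |\bar\psi_\eps|\big)\, \sigma_\eps(D), \\
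\int \mu_{\gamma,\theta}\, d\pi_\eps \le (1+2\delta)^n \Vol .
\end{gather*}
Let $\delta \to 0$. By compactness of $\mathcal G \times [0,1]$, a subsequence of $\pi_\eps$ converges weakly to a measure $\pi$, and the three estimates become (i), (ii) and (iii).
\end{proof}

\section{Proof of Theorems~\ref{Thm:A} and \ref{Thm:B}}
\label{Sec:AB}

On a single chord we need the sharp Sobolev inequality for a two-point space. For $p<2$ it appears in the work of Lata{\l}a and Oleszkiewicz \cite{LO}, and its limit as $p \to 2$ is the two-point logarithmic Sobolev inequality of \cite{DS}. We give a proof for all $p$, and write the best constant in the form suited to chords.

\begin{lemma}
\label{Lem:Two}
Let $p>1$, $p \neq 2$, and $s = 1-2/p$. For $\alpha,\beta>0$ with $\alpha+\beta=1$, put
\[
M(t) = \big((1-t)\alpha^s + t\beta^s\big)^{1/s}, \qquad C = \Big(2\int_0^1 \frac{dt}{M(t)}\Big)^{-1}.
\]
Then for all $x,y>0$,
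\begin{equation}
\label{Eq:Two}
\frac{(\alpha x^p+\beta y^p)^{2/p} - (\alpha x^2+\beta y^2)}{p-2} \le C\,(x-y)^2 .
\end{equation}
Equality holds if and only if $x=y$ or $\alpha^{2/p}x = \beta^{2/p}y$.
\end{lemma}

\begin{proof}
Let $G(x,y)$ be the right side of \eqref{Eq:Two} minus the left side. It is homogeneous of degree $2$, so it suffices to study $F(x) = G(x,1)$. Clearly $F(1)=F'(1)=0$. With $S = \alpha x^p+\beta$ we compute
\[
(S^{2/p})'' = 2\alpha x^{p-2} S^{2/p-2}\big(\alpha x^p + (p-1)\beta\big), \qquad
F'''(x) = 2(p-1)\alpha\beta\, x^{p-3} S^{2/p-3} (\alpha x^p-\beta).
\]
Thus $F''$ first strictly decreases and then strictly increases.

If $\alpha=\beta$, then $C=1/4$, and the minimum of $F''$ is $F''(1)=0$. Hence $F>0$ away from $x=1$.

Let $\alpha \neq \beta$. Integration gives
\[
(p-2)\,C = \frac{\beta^s-\alpha^s}{\alpha^{s-1}-\beta^{s-1}} .
\]
At the point $(x,y) = (\alpha^{s-1},\beta^{s-1})$ we have $\alpha x^p+\beta y^p = 1/(\alpha\beta)$ and $\alpha x^{p-1} = \alpha^{-s}$. Therefore, at this point,
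\[
\frac{p-2}{2}\,\partial_x G = (\beta^s-\alpha^s) + \alpha^s - (\alpha\beta)^s\alpha^{-s} = 0 .
\]
By symmetry $\partial_y G=0$ there, and by homogeneity $G=0$. So $F$ and $F'$ both vanish at the two distinct points $1$ and $(\beta/\alpha)^{2/p}$. Call these points $x_1<x_2$.

By Rolle's theorem, $F'$ vanishes at some $x_0 \in (x_1,x_2)$, and $F''$ has a zero in each of the intervals $(x_1,x_0)$ and $(x_0,x_2)$. By its monotonicity, $F''$ is negative between these two zeros and positive outside them. Hence $F$ strictly decreases on $(0,x_1)$, increases on $(x_1,x_0)$, decreases on $(x_0,x_2)$ and increases on $(x_2,\infty)$. It follows that $F>0$ away from $x_1$ and $x_2$.
\end{proof}

\medskip
\noindent\textbf{I. The inequality.} We show that, for $D$ and $\sigma$ as in Theorem~\ref{Thm:Chord},
\begin{equation}
\label{Eq:General}
\F_p(u;\sigma) \le \int_D |\nabla u|^2\, d\Vol
\end{equation}
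for all Lipschitz $u$ and admissible $p$. Replacing $u$ by $|u|+\eta$ with $\eta \to 0$, and using continuity in $p$, we may assume that $u>0$, $p>1$ and $p \neq 2$. Normalize $\|u\|_p=1$, and apply Theorem~\ref{Thm:Chord} to $\psi = u^p-1$. Then $e_{\gamma,\theta}(u^p)=1$ for $\pi$-almost every $(\gamma,\theta)$. We claim that every such pair satisfies
\begin{equation}
\label{Eq:OneChord}
\mu_{\gamma,\theta}(|\nabla u|^2) \ge \frac{1-e_{\gamma,\theta}(u^2)}{p-2}.
\end{equation}

If $\theta \in \{0,1\}$, the right side is zero. Otherwise take $\alpha=1-\theta$ and $\beta=\theta$ in Lemma~\ref{Lem:Two}. The numbers $J_\theta(t)$ and $M(t)$ are weighted power means of $\alpha$ and $\beta$ with exponents $1/(n-1)$ and $1-2/p$. The condition $p \le p_*$ says precisely that $1-2/p \le 1/(n-1)$, so $J_\theta \ge M$. The function $v = u \circ \gamma$ satisfies $|v'| \le \ell(\gamma)\, |\nabla u| \circ \gamma$. Hence, by the Cauchy--Schwarz inequality and Lemma~\ref{Lem:Two},
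\begin{equation}
\label{Eq:Chain}
\mu_{\gamma,\theta}(|\nabla u|^2) \ge \frac12 \int_0^1 J_\theta\, v'^2 \ge \frac12 \int_0^1 M v'^2 \ge C\,\big(v(1)-v(0)\big)^2 \ge \frac{1-e_{\gamma,\theta}(u^2)}{p-2}.
\end{equation}
This proves \eqref{Eq:OneChord}. Integrating it and using parts (iii) and (i) of Theorem~\ref{Thm:Chord}, we get
\begin{equation}
\label{Eq:Integrated}
\int_D |\nabla u|^2\, d\Vol \ge \int \mu_{\gamma,\theta}(|\nabla u|^2)\, d\pi \ge \int_\Sigma \frac{1-u^2}{p-2}\, d\sigma = \F_p(u;\sigma),
\end{equation}
which is \eqref{Eq:General}.

Under the assumptions of Theorem~\ref{Thm:B} we can take $\sigma = \lambda A$, by Lemma~\ref{Lem:RollF}(i). The inequality extends to $H^1(D)$ by density and the continuity of the trace embedding. This proves Theorem~\ref{Thm:B}. Part~I of Theorem~\ref{Thm:A} now follows from Proposition~\ref{Prop:Roll}.

\medskip
\noindent\textbf{II. Equality case.} Let $D$ be as in Theorem~\ref{Thm:A}, let $p>2$, and let $u$ be a non-constant extremal. Its trace is non-zero, so we may normalize $\|u\|_p=1$. The function $|u|$ is also an extremal, and thus a weak solution of
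\[
\Delta u = 0 \ \text{ in } D, \qquad \partial_\nu u = \frac{\lambda}{p-2}\,(u^{p-1}-u) \ \text{ on } \Sigma .
\]
By Cherrier's regularity theorem \cite{Ch}, which includes the critical exponent, and by Hopf's lemma, $|u|$ is positive and smooth on $D$. So $u$ has constant sign, and we may assume $u>0$.

Take $\sigma=\lambda A$ and $\pi$ as in part~I. Both inequalities in \eqref{Eq:Integrated} are equalities. Therefore
\begin{equation}
\label{Eq:Full}
\Vol = \int \mu_{\gamma,\theta}\, d\pi \quad \text{on the set } \{\nabla u \neq 0\},
\end{equation}
and \eqref{Eq:OneChord} is an equality for $\pi$-almost every pair.

On a set of positive $\pi$-measure, both sides of \eqref{Eq:OneChord} are positive. For such a pair, $0<\theta<1$, $v(0) \neq v(1)$, and all inequalities in \eqref{Eq:Chain} are equalities. Lemma~\ref{Lem:Two} gives $\alpha \neq \beta$. If $p<p_*$, then $J_\theta>M$ on $(0,1)$, and the second inequality in \eqref{Eq:Chain} is strict. Hence $n \ge 3$ and $p=p_*$. Equality in the first step of \eqref{Eq:Chain} shows, moreover, that $\nabla u$ is tangent to $\gamma$. If both sides of \eqref{Eq:OneChord} vanish and $\gamma$ is non-constant, then $\nabla u=0$ along $\gamma$. Thus $\nabla u$ is tangent to $\pi$-almost every non-constant chord.

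Next we show that $\diam(D) \ge 2/\lambda$. Let $x_0 \in \Sigma$ be a maximum point of $u$. By Hopf's lemma, $\nabla u(x_0)$ is a positive multiple of $\nu$. Given $\eta \in (0,\pi/2)$, choose a neighborhood $U \subset D$ of $x_0$ such that $\nabla u \neq 0$ on $U$ and $\angle(\nabla u,\nu) \le \eta$ on $U \cap \Sigma$. Let $f \ge 0$ be continuous and supported in $U$, with $f(x_0)>0$. Let $w$ be the function in \eqref{Eq:w}. By \eqref{Eq:Full},
\begin{equation}
\label{Eq:CollarEq}
\frac1\eps \int_{\{w<\eps\}} f\, d\Vol = \int \frac1\eps\, \mu_{\gamma,\theta}\big(f\, \mathbf 1_{\{w<\eps\}}\big)\, d\pi .
\end{equation}
As $\eps \to 0$, the left side tends to $\int f\, d\sigma>0$.

Constant paths contribute nothing to the right side. On a chord of length $\ell>0$ we have $w(\gamma(t)) \ge \ell^2 t(1-t)/2$, so the set $\{t : w(\gamma(t))<\eps\}$ has measure at most $8\eps/\ell^2$. Hence the integrand on the right side of \eqref{Eq:CollarEq} is at most $4\max f$. If the chord makes the angles $\phi_0$ and $\phi_1$ with the inward normals at its ends, this integrand converges to
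\[
\frac{\lambda\ell}{2}\left(\frac{(1-\theta) f(\gamma(0))}{\cos\phi_0} + \frac{\theta f(\gamma(1))}{\cos\phi_1}\right).
\]
For $\pi$-almost every chord, tangency to $\nabla u$ gives $\phi_i \le \eta$ whenever $\gamma(i) \in U$. By dominated convergence and Theorem~\ref{Thm:Chord}(i),
\[
\int f\, d\sigma \le \frac{\lambda \diam(D)}{2\cos\eta} \int e_{\gamma,\theta}(f)\, d\pi = \frac{\lambda \diam(D)}{2\cos\eta} \int f\, d\sigma .
\]
Letting $\eta \to 0$, we get $\diam(D) \ge 2/\lambda$.

At the midpoint of a diameter, \eqref{Eq:w} gives $w \ge 1/(2\lambda^2)$, which means $\rho = 1/\lambda$. By Kasue's theorem \cite{Ka83}, a compact connected manifold with $\Ric \ge 0$ and $H \ge \lambda$ that contains a point at distance $1/\lambda$ from its boundary is the Euclidean ball of radius $1/\lambda$. This completes the proof of Theorem~\ref{Thm:A}. \qed

\section{Proof of Theorem~\ref{Thm:C}}
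\label{Sec:C}

We reduce the statement to Theorem~\ref{Thm:A} by a conformal change of the metric. By scaling, assume $c=-1$. Put $R=R_\lambda$, so that $\lambda = \coth R$ and $k = 1/\sinh R$.

By Proposition~\ref{Prop:Roll}, the function $f = \cosh(R-\rho)$ satisfies $(f\circ\gamma)'' \ge f \circ \gamma$ along unit-speed geodesics. It is Lipschitz, it is smooth near $\Sigma$, and $|\nabla f|^2 = f^2-1$ almost everywhere. The Riemannian convolution of Greene and Wu \cite{GW} preserves such bounds up to an arbitrarily small error, and converges in $C^2$ where the function is smooth. We patch it with $f$ by a cutoff inside the collar where $f$ is smooth, as in \cite{XX}. For every $\eps>0$ this gives a smooth function $f_\eps$, equal to $f$ near $\Sigma$, with
\[
|f_\eps-f| \le \eps, \qquad \Hess f_\eps \ge (f-\eps)\,g, \qquad |\nabla f_\eps|^2 \le f^2-1+\eps .
\]

Fix $\tau \in (0,1)$, and put $W = f_\eps+\tau$ and $\tilde g = W^{-2}g$. For a $g$-orthonormal pair $e_1,e_2$,
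\begin{align*}
\widetilde{\sec}(e_1,e_2) &= W^2 \sec(e_1,e_2) + W\big(\Hess W(e_1,e_1) + \Hess W(e_2,e_2)\big) - |\nabla W|^2 \\
&\ge -(f+\tau)^2 + 2f(f+\tau) - (f^2-1) - O(\eps) = 1-\tau^2-O(\eps).
\end{align*}
This is positive for small $\eps$. On $\Sigma$ the function $W$ equals the constant $W_0 = \cosh R+\tau$, and $\partial_\nu W = \sinh R$. A principal curvature $\kappa$ of $\Sigma$ becomes $W_0\kappa - \sinh R$. Hence $(D,\tilde g)$ is $\tilde\lambda$-convex with $\tilde\lambda = W_0\lambda - \sinh R>0$.

Put $a=(n-2)/2$, and apply Theorem~\ref{Thm:A} on $(D,\tilde g)$ to the function $W^a u$. In terms of $g$, after an integration by parts, this gives
\begin{align*}
\Big(\lambda - \frac{\sinh R}{W_0}\Big) \F_p(u;A) &\le \int_D W^{-2a}\, |\nabla (W^a u)|^2\, d\Vol \\
&= \int_D \Big(|\nabla u|^2 - a\Big(\frac{\Delta W}{W} - \frac n2\, \frac{|\nabla W|^2}{W^2}\Big) u^2\Big) d\Vol + \frac{a \sinh R}{W_0} \int_\Sigma u^2\, dA .
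\end{align*}
Let $\eps \to 0$ and then $\tau \to 1$. We have $\sinh R/W_0 \to \sinh R/(\cosh R+1) = \lambda-k$ and, uniformly on $D$,
\[
\frac{\Delta W}{W} - \frac n2\, \frac{|\nabla W|^2}{W^2} \ge \frac{nf}{f+1} - \frac n2 \cdot \frac{f-1}{f+1} - o(1) = \frac n2 - o(1).
\]
This proves \eqref{Eq:Hyp}.

In the hyperbolic ball of radius $R$, the function $W=f+1$ is smooth, the estimates for it are equalities, and $(D,\tilde g)$ is a Euclidean ball of radius $1/\tilde\lambda$. So there \eqref{Eq:Hyp} is equivalent to the sharp inequality \eqref{Eq:Main} for that ball. \qed

\section{Proof of Theorem~\ref{Thm:D}}
\label{Sec:D}

By Lemma~\ref{Lem:RollF}(ii), the function $w$ in \eqref{Eq:w} is a rolling function. We first check that the measures $\sigma_\eps$ have bounded mass. Fix a point $o$ with $w(o)>0$, and let $t = \eps/w(o)<1$. Send each $x \in D$ to the point at distance $(1-t)|ox|$ from $o$ on a shortest path from $o$ to $x$. By concavity of $w$, the image lies in $\{w \ge \eps\}$. By triangle comparison, the map multiplies distances by at least $1-t$. Hence $\Vol\{w \ge \eps\} \ge (1-t)^n \Vol(D)$, and $\sigma_\eps(D) \le n\Vol(D)/w(o)$.

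Let $\sigma$ be a weak limit of $\sigma_\eps$ along a sequence $\eps \to 0$. We claim that $\sigma \ge \lambda A$. Let $\eta>0$. By \cite[10.6 and 12.9.1]{BGP}, $A$-almost every point of $\Sigma$ has a neighborhood with a $(1+\eta)$-bi-Lipschitz chart onto an open subset of the half-space $\{x_n \ge 0\}$, in which $\Sigma$ corresponds to $\{x_n=0\}$. Since $w \le \rho/\lambda$, near this point the set $\{w<\eps\}$ contains the slab $\{x_n<\lambda\eps/(1+\eta)\}$. So $\sigma \ge (1+\eta)^{-2n}\lambda A$ near the point. Covering by countably many such neighborhoods and letting $\eta \to 0$ proves the claim.

By \eqref{Eq:General}, it remains to see that $\F_p(u;\sigma)$ is monotone in $\sigma$. This is the classical argument of Holley and Stroock. For $p \neq 2$, comparing the function $x^{2/p}$ with its tangent line at $x = b^p$ shows that
\[
\F_p(u;\sigma) = \inf_{b>0} \int_\Sigma \frac{\frac2p\, b^{2-p}|u|^p + \big(1-\frac2p\big) b^2 - u^2}{p-2}\, d\sigma ,
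\]
and that the integrand is non-negative. Hence $\F_p(u;\lambda A) \le \F_p(u;\sigma)$. The case $p=2$ follows by continuity. \qed

\begin{remark}
\label{Rem:Lens}
Part~II of Theorem~\ref{Thm:A} needs smoothness. Let $n \ge 3$ and $\lambda=1$. Let $D \subset \mathbb R^n$ be a convex body that is the intersection of finitely many unit balls, whose centers $x_i$ satisfy $|x_i-q|^2 = 1+r^2$ for some point $q$ and some $r>0$. Put $u = (r/|x-q|)^{n-2}$.

The inversion in the sphere of radius $r$ about $q$ preserves each ball, and its Jacobian on $\Sigma$ is $u^{p_*}$. Hence $\|u\|_{p_*}=1$. On the $i$th facet, $\nu = x-x_i$ and $2\langle x-q,\nu\rangle = |x-q|^2-r^2$, so $\partial_\nu u = \frac{n-2}{2}(u^{p_*-1}-u)$. Since $u$ is harmonic, Green's formula gives equality in \eqref{Eq:Main} with $p=p_*$.

This applies to every lens, that is, to every intersection of two distinct unit balls with non-empty interior. Thus, for $n \ge 3$, the constant in the critical inequality cannot be improved even if the boundary area is prescribed. Lenses are also the solutions of the reverse isoperimetric problem for $\lambda$-convex bodies \cite{DT}.
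\end{remark}

\section{Open questions}

We close with three problems suggested by the proofs.

\medskip
\textbf{Question 1} (Singular extremals). \textit{Which $\lambda$-convex Alexandrov spaces admit a non-constant extremal in \eqref{Eq:Main} for $p=p_*$?} Among convex bodies in $\mathbb R^n$, we expect only the intersections of balls whose centers lie on a common sphere, as in Remark~\ref{Rem:Lens}.

\medskip
\textbf{Question 2} (Ricci curvature without rolling). If $D$ is $\lambda$-convex and $\Ric \ge 0$, its first non-zero Steklov eigenvalue is greater than $\lambda/2$ \cite{E97}. \textit{Does \eqref{Eq:Main} hold under these assumptions, for all admissible $p$, with $\lambda/2$ in place of $\lambda$?}

\medskip
\textbf{Question 3} (Positive curvature bounds). For $c>0$ and $n \ge 3$, inequality \eqref{Eq:Hyp} fails for the function $u \equiv 1$ on small geodesic balls. \textit{Is there a trace inequality for $\lambda$-convex domains with $\sec \ge c>0$ that is sharp in the spherical cap of radius $R_\lambda$ and implies the sharp bound on $|\Sigma|$?}

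\end{document}
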